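\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IMG}{\mathrm{IMG}}
\newcommand{\er}{\mathrm{er}}
\newcommand{\Stab}{\mathrm{Stab}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill\rule{2mm}{2.5mm}\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{The growth of iterated monodromy groups\\ of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decide, for every postcritically finite quadratic polynomial, whether its iterated monodromy group has polynomial, intermediate or exponential growth. The growth is exponential exactly when the Hubbard tree contains a cycle of subtrees which touch outside the postcritical set. In all other cases except $z^2$ and $z^2-2$, it is intermediate. In particular, the group of the airplane polynomial has intermediate growth. The proof rests on an entropy criterion for the exponential growth of groups generated by bounded automata.
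\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a postcritically finite polynomial. The way loops lift under the iterates of $f$ is recorded by a finitely generated group $\IMG(f)$, its {\em iterated monodromy group}. This group has a contracting selfsimilar action whose limit dynamical system is $f$ on its Julia set \cite{N1}. Ha\"issinsky and Pilgrim \cite{HP} proved that the limit dynamical system of a contracting recurrent action is coarse expanding conformal of finite type. This attaches a conformal dimension to the action, and they asked how it relates to algebraic quantities such as growth. For polynomials the conformal dimension is always one (see \cite[\S6]{MNZ}), yet all three types of growth occur. Some finer feature of the dynamics must govern growth. We identify that feature in degree two.

Let $f(z)=z^2+c$ be postcritically finite. Put $c_n=f^n(0)$ and $P=\{c_n:n\ge1\}$, and let $T$ be the Hubbard tree of $f$.

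\begin{defn}[Basilica type]
A {\em cycle of subtrees} is a family $(T_j)_{j\in\Z/p}$ of nondegenerate closed subtrees of $T$ such that $0\in T_0$, $f(T_j)\subset T_{j+1}$, and any two of them have at most one point in common. Such a common point is a {\em contact point}. The polynomial $f$ is of {\em basilica type} if some cycle of subtrees has a contact point outside $P$.
\end{defn}

Informally, $f$ has a renormalization whose small Julia sets touch at a point which is not postcritical. We shall use only the definition just given.

\begin{thm}[Classification]\label{thm:main}
Let $f(z)=z^2+c$ be postcritically finite.
\begin{enumerate}
\item If $c\in\{0,-2\}$, then $\IMG(f)$ is virtually cyclic.
\item If $f$ is of basilica type, then $\IMG(f)$ contains a free monoid of rank two, and so has exponential growth.
\item In all other cases, $\IMG(f)$ has intermediate growth.
\end{enumerate}
\end{thm}

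\begin{cor}\label{cor:examples}
The group $\IMG(f)$ has intermediate growth in each of the following cases:
\begin{enumerate}
\item $c$ is real and $0$ is periodic of odd period $N\ge3$; the case $N=3$ is the airplane;
\item $0$ is periodic of prime period $N$, and $T$ is not a star with $N$ legs at a fixed point;
\item $c\notin\{0,-2\}$ and the orbit of $0$ lands on a fixed point.
\end{enumerate}
\end{cor}

The groups in the first two cases are torsion-free and left orderable \cite{BN}. The third case includes the basilica $z^2-1$ tuned with $z^2-2$, so exponential growth can be lost under tuning.

\head{Earlier work.} Part (1) of Theorem \ref{thm:main} is classical. Grigorchuk and \.Zuk \cite{GZ} found a free monoid in $\IMG(z^2-1)$. Nekrashevych \cite{N2} extended this to polynomials with two touching bounded Fatou components, and tuning gives further examples. Our proof of (2) adapts their argument.

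The substance of the theorem is (3). Apart from groups of Grigorchuk type \cite{Gri}, intermediate growth was proved for $z^2+i$ by Bux and P\'erez \cite{BuP}, and for two more kneading sequences in \cite{D}. These examples, and the conjectures made from them \cite{BuP,D}, concern strictly preperiodic critical points. We know of no earlier example with a periodic critical point; Hlushchanka and Meyer \cite{HM} single out the airplane as an open case. They also show that in higher degree, exponential growth occurs without any renormalization.

\head{Erasure.} The usual proofs of subexponential growth show that most words get shorter when restricted to subtrees. In the criteria of Bartholdi and Pochon \cite{BP} and Francoeur \cite{F}, one has to count the words which never do. We replace this count by a uniqueness question: if a segment of such a bi-infinite word is erased, can its value in the group be recovered from the rest? Theorem \ref{thm:erasure} says that a group generated by a bounded automaton as in \S2 has exponential growth if and only if, for some selfsimilar stationary random word, erasure loses information at a positive rate. This depends on selfsimilarity, since a general process of positive entropy may lose nothing under erasure \cite{OW}. The method gives no explicit upper bound for the growth function.

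The notion of erasure entropy is adapted from Verd\'u and Weissman \cite{VW}. Following a random word down the tree goes back to Bartholdi and Vir\'ag \cite{BV}, and counting its traverses to \cite{BNZ,MNZ}.

\head{Organization.} In \S2 we define selfsimilar processes, and in \S3 we prove the erasure criterion. In \S4 we treat Hubbard trees and prove part (2) of Theorem \ref{thm:main}. In \S5 we show that finitely generated subgroups obeying a certain parity law are virtually abelian. In \S6 we show that selfsimilar processes obey this law, and deduce part (3).

\section{Definitions and first properties}

\subsection{Bounded automata}

Let $X$ be a set of $d\ge2$ {\em digits}. Automorphisms of the tree $X^*$ act on the right, and restrictions are defined by $(vw)^g=v^gw^{g|_v}$. Thus $(gh)|_v=g|_v\,h|_{v^g}$.

Let $S$ be a finite symmetric set of nontrivial automorphisms, called {\em letters}, such that $S\cup\{1\}$ is closed under restriction. A letter is {\em passive} if all its restrictions at some level are trivial, and {\em active} otherwise. We assume that {\em each active letter has exactly one active restriction at the first level}. Then each letter has a bounded number of nontrivial restrictions at each level. By \cite{BoN}, the group $G=\langle S\rangle$ is therefore {\em contracting}: there is a finite set, the nucleus, which contains all sufficiently deep restrictions of any given element.

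Let $\|g\|$ be the least number of active letters in a word representing $g$. The passive letters generate a finite group, so balls for $\|\cdot\|$ are finite. The group $G$ has exponential growth if and only if
\[ h=\lim_{n\to\infty}\frac1n\log\#\{g:\|g\|\le n\} \]
is positive. For each $\varepsilon>0$ there is $C_\varepsilon$ with
\begin{equation}\label{eq:ball}
\log\#\{g:\|g\|\le n\}\le(h+\varepsilon)n+C_\varepsilon\qquad(n\ge0).
\end{equation}
We also have $\sum_{x\in X}\|g|_x\|\le\|g\|$.

Let $n_0\ge1$ bound $\|\cdot\|$ on the nucleus, and put $m_0=4n_0$. Choose $b\ge1$ so that the level $b$ restrictions of all elements of norm at most $m_0$ lie in the nucleus. Cutting a word into pieces of norm at most $m_0$ gives
\begin{equation}\label{eq:half}
\|g|_v\|\le\|g\|/2\qquad\mbox{whenever $\|g\|\ge m_0$ and $|v|=b$.}
\end{equation}

\subsection{Stationary words}

A {\em block} is an active letter followed by a finite, possibly empty, word of passive letters. Let $\Omega$ be the space of sequences $\omega=(\omega_\tau)_{\tau\in\Z}$ of blocks, with the product topology and the shift $\theta$. We call the indices $\tau$ {\em times}. For a finite interval $I$, let $g_I=g_I(\omega)$ be the product in $G$ of the blocks $\omega_\tau$, $\tau\in I$. The sequence is {\em geodesic} if $\|g_I\|=|I|$ for all $I$.

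A $\theta$-invariant probability measure is called {\em stationary}. Such a measure satisfies the {\em mass transport} identity: if $F(\omega,\sigma,\tau)\ge0$ is invariant under simultaneous shifts, then $\E\sum_\tau F(\omega,0,\tau)=\E\sum_\tau F(\omega,\tau,0)$.

\head{Particles.} A {\em particle} of level $k$ is a bi-infinite trajectory in $X^k$ under the successive letters of $\omega$. Its {\em word} is obtained by restricting each letter to the current position and deleting trivial restrictions. No other simplification is made. For each time $\tau$, exactly one particle of level $k$ receives an active letter from $\omega_\tau$; we say that it {\em owns} $\tau$. A particle is {\em live} if it owns some time.

Ownership partitions $\Z$ into at most $d^k$ {\em classes} of level $k$, and these partitions refine one another. The set of times which are first or last in their level $k$ class is finite. Under a stationary measure it is therefore almost surely empty.

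Let $R\omega\in\Omega$ be the word of the level one particle owning $0$, cut into blocks so that block $0$ begins with the letter received at time $0$. Then $R^k\omega$ is the word of the level $k$ particle owning $0$. The map $R$ is defined and continuous almost everywhere for every stationary measure $\nu$. Passing to the next time in the same class is a bijection of $\Z$, so $R_*\nu$ is stationary by mass transport. Mass transport also shows that the mean length of a block under $R_*^k\nu$ is at most a constant, independent of $k$, times its mean length under $\nu$.

\begin{defn}[Selfsimilar process]
A {\em selfsimilar process} is a stationary, $R$-invariant measure $\mu$ which is concentrated on geodesic sequences and has finite mean block length. Its {\em erasure entropy} is
\[ \er(\mu)=\limsup_{n\to\infty}\frac1nH_\mu\big(g_{[0,n)}\,\big|\,\omega_\tau,\ \tau\notin[0,n)\big), \]
where $H$ denotes Shannon entropy.
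\end{defn}

We often use the following fact: if a measurable function satisfies $F\circ R\le F$, then $F\circ R=F$ almost everywhere for such a $\mu$.

\section{Erasure detects exponential growth}

\begin{thm}[Erasure criterion]\label{thm:erasure}
The group $G$ has exponential growth if and only if some selfsimilar process has positive erasure entropy.
\end{thm}

Clearly $\er(\mu)\le h$. For the rest of this section we assume $h>0$.

\subsection{A process of maximal entropy}

\begin{lemma}\label{lemma:nu}
There is a stationary measure $\nu$, using finitely many blocks, such that $H_\nu(g_I)\ge h|I|$ for all $I$, and every $R^k_*\nu$ is concentrated on geodesic sequences.
\end{lemma}

\pf Fix a passive word for each element of the passive subgroup; this gives a finite set of blocks. An element of norm $n$ is a passive element times a product of $n$ of these blocks. So there are sets $W_n$ of words of $n$ blocks, with distinct values in $G$, such that $\frac1n\log\#W_n\to h$ along a subsequence. Repeat a uniformly chosen word of $W_n$ periodically and shift it uniformly, obtaining a stationary measure $\nu_n$. Cut the word into intervals of length $\ell$, in each of the $\ell$ possible ways. Subadditivity and concavity of entropy give
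\[ \ell\log\#W_n\le nH_{\nu_n}(g_{[0,\ell)})+O(\ell^2). \]
A weak limit $\nu$ along the subsequence has the first property.

Suppose that $\|g_{[0,j)}(R^k\omega)\|<j$ with probability $\delta>0$. An interval $I$ of length $\ell$ then contains on average $\delta\ell-o(\ell)$ runs of $j$ consecutive members of a level $k$ class whose word can be shortened. At least a fraction $1/j$ of these can be chosen disjoint. Hence $\E\sum_{|v|=k}\|g_I|_v\|\le(1-\delta/j)\ell+o(\ell)$. The element $g_I$ is determined by these restrictions and its action on $X^k$. By (\ref{eq:ball}), $H_\nu(g_I)\le(h+\varepsilon)(1-\delta/j)\ell+o(\ell)$, which is false for small $\varepsilon$.\qed

Put $\mu_n=\frac1n\sum_{k<n}R^k_*\nu$. Mean block lengths are bounded, so a subsequence converges weakly to a stationary probability measure $\mu$ of finite mean block length. Being geodesic is a closed condition, and $R$ is continuous $\mu$-almost everywhere. So $\mu$ is a selfsimilar process. We will show that $\er(\mu)>0$.

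\subsection{Choice of scale}

Probabilities in this subsection refer to $\nu$. Let $I$ be an interval and $v\in X^k$. The {\em cell} of $v$ is the set of times in $I$ owned by the particle which is at $v$ at the beginning of $I$. By Lemma \ref{lemma:nu}, it has $\|g_I|_v\|$ elements. Let $M\ge m_0$. By (\ref{eq:half}), each time lies in at most $b$ cells of size in $(2^jM,2^{j+1}M]$. Summing over $j\ge0$,
\begin{equation}\label{eq:cells}
\#\{v\in X^*:\|g_I|_v\|>M\}\le2b|I|/M.
\end{equation}

Fix integers $m\ge m_0$, $L$ and $C$, and an event $\mathcal G\subset\Omega$. A vertex, or its cell, is {\em terminal} if it is the first along its branch whose cell has at most $m$ elements. The terminal cells partition $I$. Let $\tau\in I$ lie in a terminal cell of level $k$. We call $\tau$ {\em good} if $R^k\theta^\tau\omega\in\mathcal G$, and the $L+1$ members of its level $k$ class on either side of $\tau$ lie within distance $C|I|$ of $I$.

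\begin{lemma}[Many good times]\label{lemma:good}
There is $\gamma\in(0,1)$, depending only on $b$ and $d$, with the following property. Suppose $\limsup\mu_n(\mathcal G)>1-\gamma$. Then, given $m$ and $L$, there is $C$ such that for infinitely many $\ell$, the expected number of good times in an interval of length $\ell$ is at least $\gamma\ell$.
\end{lemma}

\pf Independently of $\omega$, choose intervals $\{0\}=I_0\subset I_1\subset\cdots$, where $I_i$ is the left or right half of $I_{i+1}$ according to a fair coin. Then $0$ is uniformly placed in $I_i$. It suffices to show that $0$ is good in $I_i$ with probability at least $\gamma$, for infinitely many $i$. Let $k_i$ be the level of the terminal cell of $0$ in $I_i$, so that $0=k_0\le k_1\le\cdots$.

The classes defining the terminal cells of $I_i$ are disjoint. At most $2^{i+1}/(2^jm)$ of them have more than $2^jm$ members in $I_{i+1}$, and together these have at most $2^{i+1-j}$ members in $I_i$. With (\ref{eq:half}), this gives $\IP(k_{i+1}-k_i>jb)\le2^{1-j}$. So there is $Q=Q(b,d)\ge1$ with
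\[ \E\big[(k_{i+1}-k_i)\,{\bf 1}_{k_{i+1}-k_i>Q}\big]\le\frac1{4d}. \]
Let $V=\{k_i:i<dn\}\cap[0,n)$. There are at most $d^n$ classes of level $n$, so $\IP(k_{dn}<n)\le md^n2^{-dn}\to0$. If $k_{dn}\ge n$, then $n$ is at most $Q\,\#V$ plus the sum of those of the first $dn$ jumps which exceed $Q$. Hence $\E\#V\ge n/(2Q)$ for large $n$.

Put $\gamma=1/(16dQ)$, and take $n$ large with $\mu_n(\mathcal G)>1-\gamma$. For $k\in V$, let $i=i(k)$ be least with $k_i=k$. For integers $j,q$ to be chosen, discard $k$ in each of three cases.

(a) $R^k\omega\notin\mathcal G$. This discards at most $\gamma n$ values on average.

(b) The time $0$ is among the first or last $L+1$ elements of some cell of $I_{i+q}$ with more than $2^jm$ elements. For each fixed $i$, this has probability at most $4b(L+1)/(2^jm)$, by (\ref{eq:cells}). Choose $j$ to make this at most $\gamma/d$. Then at most $\gamma n$ values are discarded on average.

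(c) $k_{i+q}\le k+jb$. An index lies in at most $jb+1$ of the intervals $[i,i+q]$ arising in this way. So at most $(jb+1)(dn+q)/(q+1)$ values are discarded. Choose $q$ to make this at most $\gamma n$ for large $n$.

If $k$ remains, the level $k+jb$ cell of $0$ in $I_{i+q}$ has more than $m$ elements. By (\ref{eq:half}), the level $k$ cell has more than $2^jm$. As (a) and (b) fail, $0$ is good in $I_i$ with $C=2^q$. Therefore
\[ \sum_{i<dn}\IP(0\mbox{ is good in }I_i)\ge\frac n{2Q}-3\gamma n\ge4\gamma dn \]
for arbitrarily large $n$, and the lemma follows.\qed

\subsection{Decoding}

\noindent{\bf Proof of Theorem \ref{thm:erasure}:} Suppose $\er(\mu)=0$. Choose $0<\varepsilon<\gamma$ with
\begin{equation}\label{eq:eps}
(h+\varepsilon)(1-\gamma)+(2db+1)\varepsilon<h.
\end{equation}
Take $m$ large. By martingale convergence, there is $L>m$ with
\[ H_\mu\big(g_{[-m,m]}\,\big|\,\omega_\tau,\ m<|\tau|\le L\big)<\varepsilon^2m. \]
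Given the blocks $\omega_\tau$ with $m<|\tau|\le L$, list the values of $g_{[-m,m]}$ of conditional probability at least $e^{-\varepsilon m}$. The list has at most $e^{\varepsilon m}$ entries. Let $\mathcal G$ be the event that $g_{[-m,m]}$ is on it. This event is open and closed, and $\mu(\mathcal G)\ge1-\varepsilon$ by Markov's inequality. Let $C$ and $\ell$ be given by Lemma \ref{lemma:good}. Put $I=[0,\ell)$, and let $\mathcal W$ consist of the $C\ell$ blocks on each side of $I$.

Let $H_n$ be the entropy of $n$ consecutive blocks under $\nu$. The mutual information of $\omega|_I$ and $\mathcal W$ is at most $H_\ell+2H_{C\ell}-H_{(2C+1)\ell}$. This is $o(\ell)$, because $H_n/n$ converges. Hence
\begin{equation}\label{eq:lower}
H_\nu(g_I\mid\mathcal W)\ge h\ell-o(\ell).
\end{equation}

We now describe $g_I$ to someone who knows $\mathcal W$. By (\ref{eq:cells}), at most $2b\ell/m$ vertices have cells with more than $m$ elements, and at most $2db\ell/m$ are terminal. We specify this finite tree and the action of $g_I$ on it. For each terminal cell we give its size, say whether it contains a good time, and if so give the rank of one. These data have entropy $O(\ell\log m/m)$. It remains to give $g_I|_v$ for each terminal $v$.

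Suppose the cell of $v\in X^k$ contains a chosen good time $\tau$. The positions $v$ and $v^{g_I}$ of its particle at the two ends of $I$ are known. So $\mathcal W$ determines the word of this particle on both sides of $I$, up to distance $C\ell$. With the size and the rank, this gives the blocks of $R^k\theta^\tau\omega$ with indices $m<|j|\le L$. It also gives elements $a,a'$ such that
\[ g_{[-m,m]}(R^k\theta^\tau\omega)=a\cdot g_I|_v\cdot a'. \]
The left side is on a known list, so there are at most $e^{\varepsilon m}$ possibilities for $g_I|_v$.

For the other terminal cells, whose expected total size is at most $(1-\gamma)\ell$, we use (\ref{eq:ball}). Altogether
\[ \frac1\ell H_\nu(g_I\mid\mathcal W)\le(h+\varepsilon)(1-\gamma)+2db\varepsilon+O\Big(\frac{\log m+C_\varepsilon}m\Big), \]
where the implied constant depends only on $b$ and $d$. For $m$ large the last term is below $\varepsilon$. This contradicts (\ref{eq:eps}) and (\ref{eq:lower}).\qed

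\section{Hubbard trees}

\subsection{Generators}

From now on $f(z)=z^2+c$ is postcritically finite, with $c\ne0$. The {\em vertices} of $T$ are the points $c_n$, $n\ge0$, and the branch points. We use the following standard facts \cite{DH,BKS}.
\begin{itemize}
\item The tree $T$ is spanned by the $c_n$, and $f:T\to T$ maps vertices to vertices.
\item The set $T\setminus\{0\}$ has at most two components. Their closures are the {\em sides}, labelled by $X=\{0,1\}$. The map $f$ is injective on each side.
\item {\bf [Expansion]} Every edge has an iterated image containing $0$.
\end{itemize}

Bartholdi and Nekrashevych \cite[Theorem 5.1]{BN} compute $G=\IMG(f)$ from the kneading sequence, which lists the sides containing $c_1,c_2,\ldots$. Their result is as follows. The group is generated by elements $s_q$, $q\in P$. Only $s_{c_1}$ exchanges the two digits, and
\[ s_q|_x=\begin{cases}s_{q'}&\mbox{if $q'\in P$ lies on side $x$ and $f(q')=q$,}\\ 1&\mbox{if there is no such $q'$.}\end{cases} \]
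If $0\in P$, it is counted here on one side only; otherwise the $s_q$ are involutions. The set $S=\{s_q^{\pm1}\}$ satisfies the assumptions of \S2, and $s_q$ is active exactly when $q$ is periodic.

Let $\chi_n(g)\in\Z/2$ be the parity of the number of letters $s_{c_n}^{\pm1}$ in a word for $g$. It equals the parity of the number of level $n-1$ restrictions of $g$ which exchange the digits. So $\chi_n$ is a well defined homomorphism.

\subsection{Contact points and free monoids}

\begin{lemma}[Contact points]\label{lemma:contact}
Suppose the cycle $(T_j)_{j\in\Z/p}$ has a contact point. Then there are a divisor $r<p$ of $p$ and a periodic orbit $(\alpha_i)_{i\in\Z/r}$ such that, for $j\ne j'$, the set $T_j\cap T_{j'}$ is $\{\alpha_j\}$ if $j\equiv j'\bmod r$, and is empty otherwise.
\end{lemma}

\pf Form the bipartite incidence graph of the $T_j$ and the contact points. It is a forest, because $T$ is a tree. Since $f(T_j\cap T_{j'})\subset T_{j+1}\cap T_{j'+1}$, the map $f$ induces an automorphism of order $p$. The components therefore correspond to the residue classes modulo some $r<p$. The map $f^r$ fixes a vertex in each component. This vertex is not one of the $T_j$, so it is a contact point. It is adjacent to one, hence to all, of the $T_j$ in its component. A second contact point there would create a circuit.\qed

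\begin{prop}[Free monoids]\label{prop:free}
If $f$ is of basilica type, then $G$ contains a free monoid of rank two.
\end{prop}

\pf Take a cycle as in the definition. By Lemma \ref{lemma:contact}, none of its contact points is in $P$. So the sets $P\cap T_j=\{c_n:n\ge1,\ n\equiv j\}$ are disjoint, and $0$ lies only in $T_0$. Let $E_j$ be the set of products of the $s_q$, $q\in P\cap T_j$, each taken once, in any order.

If $j\ne1$, an element of $E_j$ fixes the digits. Its restriction at the side of $T_{j-1}$ lies in $E_{j-1}$, and its other restriction is trivial. An element of $E_1$ exchanges the digits, and the product of its two restrictions lies in $E_0$. An element of finite order in $E_j$ would thus give one of half that order in $E_0$. So all these elements have infinite order.

We claim that $x\in E_i$ and $y\in E_j$ generate a free monoid whenever $i\ne j$ and $i\equiv j\bmod r$. Otherwise take, over all such choices, distinct positive words $W,W'$ with the same value and least total length. If $i,j\ne1$, then $T_{i-1}\cup T_{j-1}$ is connected and avoids $0$. Restricting at its side gives the same relation for the indices $i-1,j-1$. So we may assume $i=1$.

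Let $\xi$ be the side of $T_{j-1}$. Put $a=x|_\xi$, $z=x^2|_\xi\in E_0$ and $t=y|_\xi\in E_{j-1}$. For $W=y^{k_0}xy^{k_1}\cdots xy^{k_n}$, put
\[ W_0=t^{k_0}zt^{k_2}zt^{k_4}\cdots,\qquad W_1=zt^{k_1}zt^{k_3}\cdots. \]
The restrictions of $W$ are $W_0$ and $a^{-1}W_1a$ if $n$ is even, and $W_0a$ and $a^{-1}W_1$ if $n$ is odd. The parity of $n$ is the same for $W'$. So $W_0=W_0'$ and $W_1=W_1'$ in $G$. The pair $(W_0,W_1)$ determines $W$ and has the same total length. By minimality, one of the two new relations is between empty words. Then $W=W'$ has the form $y^k=y^{k'}$ or $xy^k=xy^{k'}$, which is impossible.\qed

\subsection{The model forest}\label{secn:forest}

{\em In the rest of the paper, $f$ is not of basilica type.}

Call $r\ge1$ {\em admissible} if the trees $K_i$, $i\in\Z/r$, spanned by the sets $\{c_n:n\ge0,\ n\equiv i\}$ are pairwise disjoint. There are finitely many admissible integers, and $1$ is one of them. Fix an admissible $r$. If some $K_i$ is a point, then all are, and $0$ has period $r$. Assume that this is not the case.

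The postcritical points of $K_0$ span a tree containing $0$, since otherwise the iterates of that tree would avoid $0$, contrary to [Expansion]. Hence the endpoints of the $K_i$ lie in $P$, and $f(K_i)=K_{i+1}$.

Let $K=\bigcup K_i$. Let $F$ be maximal among the unions of edges $F\subsetneq K$ with $f(F)\subset F$; it may be empty. Collapse each component of $F$ to a point. This gives a forest $\bar K$ with components $\bar K_i$, and we write $\bar q$ for the image of a point $q$.

For edges of $\bar K$, write $e\to e'$ if $f(e)\supset e'$, and call $e$ a {\em predecessor} of $e'$. Every edge has a predecessor, and by maximality of $F$ this transition graph is strongly connected. Give the edges their Perron--Frobenius lengths. Then $f$ induces a map $\varphi:\bar K\to\bar K$, which we take to be linear on each edge, of constant slope $\lambda$.

Each edge lies on one side, and all edges at a vertex other than $\bar c_0$ lie on the same side. Distinct edges on the same side have no common successor. So $\varphi$ is injective on any subtree whose edges are on one side.

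Let $p$ be the period of the transition graph, a multiple of $r$. Let $C_j$, $j\in\Z/p$, be the unions of the edges in its cyclic classes. Each $C_j$ is a high iterated image of one edge, hence a subtree. Number them so that $\varphi(C_j)=C_{j+1}$ and $\bar c_n\in C_n$.

\begin{prop}[Structure of the forest]\label{prop:forest}\
\begin{enumerate}
\item The vertex $\bar c_1$ is an endpoint. We denote its edge by $e_*$.
\item Either $p=r$, or $0$ is not periodic and the $C_j$ in $\bar K_i$ meet exactly at one vertex. In the second case this vertex is a single point $\alpha_i$ of $T$, and $c_n=\alpha_n$ for all large $n$.
\item Exactly two edges meet $\bar c_0$. They lie on different sides, and both are predecessors of $e_*$. In particular $\lambda>1$.
\end{enumerate}
\end{prop}

\pf {\bf 1.} Every endpoint of $\bar K$ is some $\bar c_n$ with $n\ge1$. Take the least $n\ge1$ for which $\bar c_n$ is an endpoint. By minimality, none of $\bar c_1,\ldots,\bar c_{n-1}$ equals $\bar c_0$. So valence does not decrease along $\bar c_1,\ldots,\bar c_n$.

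{\bf 2.} A vertex shared by two of the $C_j$ maps to another shared vertex. By (1), its orbit avoids $\bar c_1$, hence $\bar c_0$. By [Expansion], it is a single point of $T$. So the preimages of the $C_j$ in $K$ form a cycle of subtrees. If $p>r$, this cycle has contact points, and they lie in $P$ by assumption. Lemma \ref{lemma:contact} gives the claim. It also follows that $\bar c_0$ is then not periodic under $\varphi$.

{\bf 3.} By (1), each side has at most one edge at $\bar c_0$, and such an edge is a predecessor of $e_*$. Suppose there is only one. Then $\varphi$ is a homeomorphism of $\bar K$, and it permutes the vertices and the edges. So $\bar c_0$ is periodic, $p=r$, and each $\bar K_i$ is a single edge. The map $\varphi^r$ cannot fix $\bar c_0$, since $K_0$ is not collapsed. It therefore reverses the edge $\bar K_0$, and $f^r$ has a fixed point in the interior of the corresponding edge of $T$. The orbit of this point cuts the $K_i$ into a cycle of $2r$ subtrees, with contact points outside $P$. This is excluded.

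Finally, $\lambda>1$ because the transition graph is strongly connected and is not a simple cycle.\qed

\head{The doubled forest.} Let $D$ be $X\times\bar K$ with $(0,\bar c_1)$ and $(1,\bar c_1)$ identified. The map $\iota(y)=(\mbox{side of }y,\varphi(y))$ embeds $\bar K$ in $D$. The recursion for the generators gives
\begin{equation}\label{eq:letters}
s_q^{\pm1}|_x=s_{q'}^{\pm1}\quad\Longrightarrow\quad\iota(\bar q')=(x,\bar q).
\end{equation}

\head{Types.} A {\em type} is a nonempty set $\Sigma\subset\Z/p$ contained in one residue class modulo $r$. Put
\[ C_\Sigma=\bigcup_{j\in\Sigma}C_j,\qquad P_\Sigma=\{q\in P:\bar q\in C_\Sigma\},\qquad G_\Sigma=\langle s_q:q\in P_\Sigma\rangle. \]
By Proposition \ref{prop:forest}, $C_\Sigma$ is a tree, each of its endpoints is the image of a point of $P_\Sigma$, and $P_\Sigma=\{c_n:n\ge1,\ n\in\Sigma\}$.

If $1\in\Sigma$, we call both digits {\em live} for $\Sigma$. If $1\notin\Sigma$, then $G_\Sigma$ fixes the digits and $C_{\Sigma-1}$ lies on one side; only the digit of that side is called live.

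\begin{lemma}\label{lemma:types}
The restrictions of generators of $G_\Sigma$ at live digits are trivial or generators of $G_{\Sigma-1}$. At a digit which is not live, at most one generator has a nontrivial restriction, and this is a passive involution. If $g\in G_\Sigma$, $n\ge1$ and $n+1\in\Sigma$, then
\begin{equation}\label{eq:chi}
\chi_{n+1}(g)=\sum_{x\ \mathrm{live}}\chi_n(g|_x).
\end{equation}
\end{lemma}

\pf Points of $P_{\Sigma-1}$ lie on live sides, which gives (\ref{eq:chi}). Suppose $c_n\in P\setminus P_{\Sigma-1}$ and $c_{n+1}\in P_\Sigma$. Then $n+1\notin\Sigma$, so $p>r$ and $c_{n+1}=\alpha_{n+1}$. As $\alpha_n\in P_{\Sigma-1}$, the point $c_n$ is the nonperiodic preimage of $\alpha_{n+1}$. Thus $C_n$ contains the points $\bar c_n$ and $\alpha_n$, on opposite sides. This forces $n\equiv0\bmod p$. So $1\notin\Sigma$, and the side of $c_n$ is not live.\qed

Let $X_\Sigma$ be the tree of {\em live vertices} $x_1\cdots x_k$, in which $x_{i+1}$ is live for $\Sigma-i$. The group $G_\Sigma$ preserves $X_\Sigma$, and its restrictions at live vertices of level $k$ lie in $G_{\Sigma-k}$.

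\section{A finiteness principle for balanced subgroups}

\subsection{Balanced subgroups}

For $g\in G_\Sigma$, consider the vector of parities of the letters $s_q$, $q\in P_\Sigma$. Call $g$ {\em even} if all its entries are $0$, and {\em odd} if all are $1$. Let $\beta_\Sigma(g)$ be the class of this vector modulo constant vectors. Thus $\beta_\Sigma$ is a homomorphism whose kernel consists of the even and the odd elements. We drop the subscript when the type is clear.

\begin{defn}[Balanced]
A subgroup $H\le G_\Sigma$ is {\em balanced} if $\beta(g|_v)=0$ whenever $g\in H$ fixes $v\in X_\Sigma$.
\end{defn}

If $H$ is balanced, so are its conjugates in $G_\Sigma$, and so are the groups $H_v=\{g|_v:g\in\Stab_H(v)\}$ for $v\in X_\Sigma$.

\begin{lemma}\label{lemma:odd}\
\begin{enumerate}
\item Let $g\in G_\Sigma$ be odd and $x$ live. Put $g'=g^2|_x$ if $1\in\Sigma$, and $g'=g|_x$ otherwise. Then $g'$ is odd and $\|g'\|\le\|g\|$. The element $g$ is transitive on each level of $X_\Sigma$.
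\item A nontrivial element of a balanced group has an odd restriction at some live vertex which it fixes.
\item An element of a balanced group is trivial if it is represented by a word in the generators of $G_\Sigma$ which omits one of them.
\end{enumerate}
\end{lemma}

\pf {\bf 1.} The element $g'$ is the product of the restrictions of $g$ at the live digits. Apply (\ref{eq:chi}) and induction.

{\bf 2.} An even element fixes both digits. By Lemma \ref{lemma:types}, its restriction at a digit which is not live is trivial. So if no odd restriction ever appears, the element fixes every level.

{\bf 3.} Such an element is even. By (2) and induction, it suffices to show that its restrictions at live digits also omit a generator. Let $s_{c_n}$ be omitted, with $n\in\Sigma$. If $n\ge2$, the restrictions omit $s_{c_{n-1}}$. If $n=1$, each restriction uses letters from one side only. But $C_{\Sigma-1}$ has an endpoint on each side, by Proposition \ref{prop:forest}(3).\qed

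\subsection{Cores}

\begin{thm}[Balanced implies virtually abelian]\label{thm:balanced}
Every finitely generated balanced subgroup $H\le G_\Sigma$ is virtually abelian.
\end{thm}

We represent subgroups by finite graphs, in the manner of Stallings \cite{St}. Restriction does not increase the number of edges, while passing to a double cover tends to increase the first Betti number $b_1$.

\medskip
\pf Let $\mathcal X_\Sigma$ be the connected graph obtained from $G_\Sigma\times C_\Sigma$ by identifying $(g,\bar q)$ with $(gs_q,\bar q)$, for $q\in P_\Sigma$. The group $G_\Sigma$ acts on it on the left. The stabilizer of a vertex is conjugate to a subgroup generated by a proper subset of the generators. By Lemma \ref{lemma:odd}(3), $H$ acts freely.

A {\em core} for $H$ is a finite subgraph $\Gamma\subset H\backslash\mathcal X_\Sigma$ whose preimage $\widehat\Gamma$ in $\mathcal X_\Sigma$ is nonempty and connected. Cores exist since $H$ is finitely generated, and $H$ is a quotient of $\pi_1(\Gamma)$.

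\head{Restricting a core.} The part of $D$ lying over $C_\Sigma$ at the live digits is a tree containing $\iota(C_{\Sigma-1})$. Let $\rho$ be the nearest point retraction to this subtree, followed by $\iota^{-1}$. For a live digit $x$, define
\[ \psi_x:\mathcal X_\Sigma\to\mathcal X_{\Sigma-1},\qquad\psi_x(g,y)=\big(g|_x,\ \rho(x^g,y)\big). \]
This is well defined by (\ref{eq:letters}). It is $\lambda^{-1}$-Lipschitz, and equivariant with respect to $\Stab_H(x)\to H_x$.

Let $x$ range over representatives of the $H$-orbits of live digits. The disjoint union $\widetilde\Gamma$ of the graphs $\Stab_H(x)\backslash\widehat\Gamma$ covers $\Gamma$, with degree two if $1\in\Sigma$ and one otherwise. An edge of $\Gamma$ over $e'$ has one lift for each live value of the digit $x^g$. If $e'$ has a predecessor $e$ on that side, then $\psi_x$ maps this lift homeomorphically to the corresponding subarc of an edge over $e$. Otherwise the lift is {\em collapsed} to a point.

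Take the image of $\Stab_H(x)\backslash\widehat\Gamma$ in $H_x\backslash\mathcal X_{\Sigma-1}$, and trim the edges which are only partly covered. (If the image lies inside one edge, replace it by a vertex.) The result is a core for $H_x$. Let $\Gamma^1$ be the disjoint union of these cores. Repeating the construction on each component gives graphs $\Gamma^k$, of type $\Sigma-k$.

Let $M_k(e)$ be the number of edges of $\Gamma^k$ over $e$. By construction,
\begin{equation}\label{eq:M}
M_{k+1}(e)\le M_k(e')\qquad\mbox{whenever }e\to e'.
\end{equation}
Fix $j\in\Sigma$. For $n$ large, every edge of $C_{j-k-n}$ leads in $n$ steps to every edge of $C_{j-k}$. So the maximum of $M_{k+n}$ on the former is at most the minimum of $M_k$ on the latter. Hence $M_k$ is eventually a constant on $C_{j-k}$, independent of $k$, and equality holds in (\ref{eq:M}). From now on we consider only such $k$. Equality means that nothing is trimmed, and that distinct uncollapsed edges of $\widetilde\Gamma^k$ have images with disjoint interiors.

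\head{Claim.} {\em The map $H_1(\widetilde\Gamma^k)\to H_1(\Gamma^{k+1})$ is injective.}

Call a loop in a core {\em neutral} if it lifts to a loop in $\widehat\Gamma$. The lifts of a neutral loop $\zeta$ to $\widetilde\Gamma^k$ are loops. Their images in $\Gamma^{k+1}$ are neutral, and are shorter by a factor of at least $\lambda$. Every edge has an uncollapsed lift. So if $\zeta$ is nonzero in homology, then so is one of these images. Iterating would give arbitrarily short loops which are nonzero in homology. Thus neutral loops are null-homologous.

A class in the kernel is supported on collapsed edges. If $1\notin\Sigma-k$, there are none. Otherwise, suppose there is a simple loop of collapsed edges. By Proposition \ref{prop:forest}(3), it contains no edge over $e_*$. The digit is therefore constant along it, and its projection $\zeta$ to $\Gamma^k$ uses no edge twice. So $\zeta$ is nonzero in homology. On the other hand, the deck transformation defined by $\zeta$ is conjugate to a word omitting $s_{c_1}$. By Lemma \ref{lemma:odd}(3), $\zeta$ is neutral. This contradiction proves the Claim.

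\medskip
We now have $b_1(\Gamma^k)\le b_1(\widetilde\Gamma^k)\le b_1(\Gamma^{k+1})$. These numbers are bounded by the number of edges, so they are eventually equal. Take such a $k$ with $1\in\Sigma-k$. A double cover of a connected graph with $b_1\ge2$ has larger $b_1$. So every component of $\Gamma^k$ has $b_1\le1$, and $H_v$ is cyclic for every live vertex $v$ of level $k$. By Lemma \ref{lemma:odd}(1) and (2), $H$ acts faithfully on $X_\Sigma$. Hence the finite index subgroup fixing all these $v$ embeds in $\prod_vH_v$.\qed

\section{Selfsimilar processes have zero erasure entropy}

\begin{thm}\label{thm:zero}
If $f$ is not of basilica type, every selfsimilar process $\mu$ for $G$ has $\er(\mu)=0$.
\end{thm}

\subsection{Words as paths}

Let $r(\omega)$ be the largest admissible $r$ such that all letters of $\omega$ belong to a single $K_i$. Since $P\cap f^{-1}(K_i)\subset K_{i-1}$, we have $r(R\omega)\ge r(\omega)$. So $r(\omega)$ is almost surely invariant under $\theta$ and $R$. Conditioning on its value changes entropies by a bounded amount, and we may assume that it is a constant $r$. If the $K_i$ are points, then $g_{[0,n)}$ is a power of one generator and has entropy $O(\log n)$. We therefore assume that they are not, and use the notation of \S\ref{secn:forest}.

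The {\em path} of $\omega$ visits in order the vertices $\bar q$ of its letters $s_q^{\pm1}$, and joins them by arcs in $\bar K$. Almost surely, each edge it traverses is traversed infinitely often in the past and in the future.

The path is not constant. Indeed, if all letters had the same $q$, then either $0$ would have period $r(\omega)$, or $s_q$ would be an involution and $\omega$ would not be geodesic. Suppose next that all letters lie in one component of $F$. This component contains a periodic point, since there are active letters. By [Expansion], it belongs to a periodic cycle of components of $F$ through $0$. The length of this cycle is admissible, is a multiple of $r$, and is at most $r(\omega)$. So it equals $r$, which gives $F=K$, a contradiction.

Given $e\to e'$, we {\em assign} each traversal of $e'$ by the path to the level one particle whose digit at that moment is the side of $e$.

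\begin{lemma}[No backtracking]\label{lemma:noback}
Almost surely the following holds for all $e\to e'$. Every traversal of $e'$ is assigned to a live particle. Between two consecutive letters of its word, a live particle is assigned one traversal if $e$ separates these letters, and none otherwise.
\end{lemma}

\pf A particle lifts the path of $\omega$ to a path in $D$, whose first coordinate is its digit. The lift is continuous, since the digit changes only at $\bar c_1$. By (\ref{eq:letters}), it passes in order through the images under $\iota$ of the letters of the particle. Let $J\subset e$ be the arc mapped onto $e'$. The lift crosses $\iota(J)$ exactly at the traversals assigned to the particle. As $D$ is a forest, this happens at least once between letters separated by $e$.

Let $n_e$ be the mean number of traversals of $e$ per block. It is finite, because the mean block length is. Mass transport and $R$-invariance give $n_e\le n_{e'}$, with equality only if there are no assigned traversals besides those just found. Equality holds because the transition graph is strongly connected.\qed

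The {\em type} $\Sigma(\omega)$ is the set of $j$ such that the path traverses an edge of $C_j$. All letters of $\omega$ lie in $P_{\Sigma(\omega)}$. We have $\Sigma(R\omega)\subset\Sigma(\omega)-1$, so equality holds almost surely.

If $j\in\Sigma(\omega)$, then the path of $R^n\omega$ traverses an edge of $C_{j-n}$. Taking $n$ large shows that the path of $\omega$ traverses every edge of $C_j$. In particular, if $1\in\Sigma(\omega)$, it traverses $e_*$, and both particles are live by Proposition \ref{prop:forest}(3). With Lemma \ref{lemma:types}, this shows that the live particles are exactly those at the vertices of $X_{\Sigma(\omega)}$.

Fix a set $Y$ of full measure, invariant under $\theta^{\pm1}$ and $R$, on which all these statements hold. We also regard its elements as bi-infinite words of letters.

\subsection{The parity law}

A {\em turn} at an oriented edge $\vec e$ consists of a traversal of $\vec e$, a run of letters at its head, and a traversal back. It is {\em even} if the run contains an even number of letters $s_{c_1}^{\pm1}$. Orient $e_*$ towards $\bar c_1$. A turn at any other oriented edge is even.

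\begin{lemma}[Visits to $\bar c_1$ are odd]\label{lemma:turns}
No word of $Y$ has an even turn at $\vec e_*$.
\end{lemma}

\pf Suppose a word has an even turn at $\vec e\,'$, and let $\vec e\to\vec e\,'$ with matching orientations. Both traversals are assigned to the same particle. By Lemma \ref{lemma:noback}, it is live and receives a letter between them. By (\ref{eq:letters}), any such letter lies at the end of the arc $J\subset\vec e$ mapped onto $\vec e\,'$. Letters lie at vertices. So $\vec e\,'$ is the last edge of $\varphi(\vec e)$, and the word of the particle has a turn at $\vec e$.

Now suppose there is an even turn at $\vec e_*$. Let $\vec e_0$ be either of the two edges with head $\bar c_0$. By the previous paragraph, $\vec e_0$ carries a turn. We can go on choosing predecessors $\cdots\to\vec e_2\to\vec e_1\to\vec e_0$ until we reach $\vec e_*$. Each carries a turn, and $\vec e_i$ is the last edge of $\varphi(\vec e_{i+1})$.

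If the sequence were infinite, its heads would form a backward orbit of $\bar c_0$ in a finite set. They would then run through the periodic orbit of $\bar c_0$, which contains $\bar c_1$. So the sequence stops, at $\vec e_k=\vec e_*$. Here $k$ is the least integer with $\varphi^k(\bar c_1)=\bar c_0$, since otherwise it would have stopped earlier. Thus $\vec e_0$ is determined by $\vec e_*$. But there were two choices for $\vec e_0$.\qed

Consider factorizations $uwv$ of words of $Y$, with $u$ left-infinite, $w$ finite and $v$ right-infinite. The type is determined by $u$ alone, and by $v$ alone. For a live vertex $x$, let $u_x$ be the restriction of $u$ along the particle which ends at $x$. Let $v_x$ be the restriction of $v$ along the particle which starts at $x$. Then $u_x\cdot w|_x\cdot v_{x^w}$ is again such a factorization.

A function of factorizations, with values in a vector space over $\Z/2$, is {\em exact} if it has the form $A(u)+B(v)$, with $A$ and $B$ measurable. If we evaluate an exact function on $u_x\cdot w|_x\cdot v_{x^w}$ and sum over the live digits $x$, the result is exact, because $w$ permutes these digits.

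\begin{prop}[Parity law]\label{prop:parity}
On words of type $\Sigma$, the function $\beta_\Sigma(w)$ is exact.
\end{prop}

\pf Write $\sim$ for equality modulo exact functions. Let $N_{\vec e}$ be the number, modulo $2$, of traversals of $\vec e$ between the last letter of $u$ and the first letter of $v$. Since $\bar K$ is a forest, reversing $\vec e$ changes $N_{\vec e}$ by an exact function. If $\vec e\to\vec e\,'$, Lemma \ref{lemma:noback} gives
\begin{equation}\label{eq:N}
N_{\vec e\,'}(u,w,v)\sim\sum_{x\ \mathrm{live}}N_{\vec e}(u_x,w|_x,v_{x^w}).
\end{equation}
Indeed, the difference counts the assigned traversals inside $u$ after the last letter of each $u_x$, and those inside $v$ before the first letter of each $v_x$.

Any two edges of $C_j$ are reached from a common edge in the same number of steps. By (\ref{eq:N}) and induction on this number, their functions $N$ are equivalent. Denote their class by $N_j$.

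If $1\in\Sigma$, then $\chi_1(w)\sim N_1$ by Lemma \ref{lemma:turns}. The exact terms come from the runs of letters at $\bar c_1$ which end $u$ and begin $v$. By (\ref{eq:chi}), (\ref{eq:N}) and induction, $\chi_n(w)\sim N_n$ for all $n\ge1$ in $\Sigma$. Thus $\chi_n\sim\chi_{n+p}$ for such $n$. If $p>r$, we also have $\chi_n=\chi_{n+r}$ for large $n$, by Proposition \ref{prop:forest}(2). In either case $\chi_n\sim\chi_{n'}$ for all $n,n'\in\Sigma$.\qed

\subsection{Colorings}

A {\em coloring} of type $\Sigma$ is a function $\Pi$ on $X_\Sigma$ whose values at level $k$ lie in the target of $\beta_{\Sigma-k}$. The group $G_\Sigma$ acts on colorings on the right by
\[ (\Pi g)(x^g)=\Pi(x)+\beta(g|_x). \]
The stabilizer of a coloring is balanced. Put $\Pi|_x(y)=\Pi(xy)$, so that $(\Pi g)|_{x^g}=\Pi|_x\cdot g|_x$.

Write $\beta(w)=A(u)+B(v)$ as in Proposition \ref{prop:parity}. Taking $w$ empty shows that $A(u)=B(v)$ whenever $uv\in Y$. Hence $A(uw)=A(u)+\beta(w)$. Define $\Pi_u(x)=A(u_x)$. Then $\Pi_{uw}=\Pi_uw$, and $\Pi_{uw}(x)=B(v_x)$ depends only on $v$. Consequently
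\begin{equation}\label{eq:fill}
uwv,\ uw'v\in Y\quad\Longrightarrow\quad w'w^{-1}\in\Stab(\Pi_u).
\end{equation}

\noindent{\bf Proof of Theorem \ref{thm:zero}:} Let $\kappa(\Pi)\in[0,\infty]$ be the least norm of an odd element fixing $\Pi$. By conjugation and Lemma \ref{lemma:odd}(1),
\begin{equation}\label{eq:kappa}
\kappa(\Pi g)\le\kappa(\Pi)+2\|g\|,\qquad\kappa(\Pi|_x)\le\kappa(\Pi).
\end{equation}
Let $\Pi(\omega)$ be the coloring of the part of $\omega$ before time $0$, and put $\kappa(\omega)=\kappa(\Pi(\omega))$. Then $\kappa\circ R\le\kappa$, so we may assume that $\kappa\circ R=\kappa$ on $Y$.

\head{Case 1: $\kappa(\omega)=\infty$.} For a live vertex $x$ of level $k$, the coloring $\Pi(\omega)|_x$ is a translate of some $\Pi(R^k\theta^\tau\omega)$. So it is fixed by no odd element. By Lemma \ref{lemma:odd}(2), the stabilizer of $\Pi(\omega)$ is trivial. By (\ref{eq:fill}), $g_{[0,n)}$ is determined by the blocks outside $[0,n)$.

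\head{Case 2: $\kappa(\omega)<\infty$.} For any $\tau$ we have $\Pi(\theta^\tau\omega)=\Pi(\omega)g$ with $g\in G_\Sigma$. For large $k$, the level $k$ restrictions of $g$ lie in the nucleus. So (\ref{eq:kappa}) gives
\[ \kappa(\theta^\tau\omega)=\kappa(R^k\theta^\tau\omega)\le\kappa(\omega)+2n_0. \]
Call two colorings {\em similar} if their difference is constant on each level. Odd elements are transitive on the levels of $X_\Sigma$, so colorings fixed by the same odd element are similar. Hence the colorings $\Pi(\theta^\tau\omega)$, $\tau\in\Z$, fall into a finite set $\Theta(\omega)$ of similarity classes. There are only countably many possibilities for this set.

Fix such a set $\Theta$. Join two of its elements by an edge labelled $g$ whenever $g\in G_\Sigma$ is the value of a block and carries one to the other. This graph is finite. So the labels of the loops at a vertex $[\Pi]$ form a finitely generated group $H'$. The map $g\mapsto\Pi g-\Pi$ is a homomorphism from $H'$ to a vector space over $\Z/2$. Its kernel has finite index and fixes $\Pi$. By Theorem \ref{thm:balanced}, $H'$ is virtually abelian. It follows that the labels of the paths of length $n$ in the graph take polynomially many values. If $\Theta(\omega)=\Theta$, then $g_{[0,n)}$ is one of them.

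\medskip
Given $\eta>0$, choose finitely many sets $\Theta$ which account for Case 2 up to probability $\eta$. Combining the two cases and using (\ref{eq:ball}) on the remainder,
\[ H_\mu\big(g_{[0,n)}\,\big|\,\omega_\tau,\ \tau\notin[0,n)\big)\le O_\eta(\log n)+\eta(h+1)n. \]
Hence $\er(\mu)=0$.\qed

\subsection{Conclusion}

\noindent{\bf Proof of Theorem \ref{thm:main}:} For $c=0$ and $c=-2$, the group is infinite cyclic and infinite dihedral, respectively \cite{BN}. Part (2) is Proposition \ref{prop:free}. In the remaining cases, Theorems \ref{thm:erasure} and \ref{thm:zero} show that the growth is subexponential. By \cite[\S\S3--4]{BN} the group is weakly branch, so it contains direct products of arbitrarily many infinite subgroups. It is therefore not virtually nilpotent. By Gromov's theorem \cite{Gro}, its growth is not polynomial.\qed

\noindent{\bf Proof of Corollary \ref{cor:examples}:} Let $N$ be the period of the periodic orbit in $P$. Suppose there is a cycle of subtrees with contact points outside $P$, and let $r<p$ be as in Lemma \ref{lemma:contact}. The sets $P\cap T_j$ are disjoint, so $p$ divides $N$. This is impossible in case (3). If $c$ is real, then $T$ is an interval, so $p=2r$ and $N$ is even. If $0$ has prime period, then $p=N$ and $r=1$, so $T$ is the star with legs $[\alpha_0,c_j]$. Thus $f$ is not of basilica type in any of the three cases.\qed

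\begin{thebibliography}{MNZ}
\bibitem[BN]{BN} L. Bartholdi and V. Nekrashevych. Iterated monodromy groups of quadratic polynomials, I. {\em Groups Geom. Dyn.} 2 (2008), 309--336.
\bibitem[BNZ]{BNZ} L. Bartholdi, V. Nekrashevych and T. Zheng. Growth of groups with linear Schreier graphs. Preprint, 2022.
\bibitem[BP]{BP} L. Bartholdi and F. Pochon. On growth and torsion of groups. {\em Groups Geom. Dyn.} 3 (2009). arXiv:0712.4005.
\bibitem[BV]{BV} L. Bartholdi and B. Vir\'ag. Amenability via random walks. {\em Duke Math. J.} 130 (2005), 39--56.
\bibitem[BoN]{BoN} E. Bondarenko and V. Nekrashevych. Post-critically finite self-similar groups. {\em Algebra Discrete Math.} (2003), no.~4, 21--32.
\bibitem[BKS]{BKS} H. Bruin, A. Kaffl and D. Schleicher. Existence of quadratic Hubbard trees. {\em Fund. Math.} 202 (2009).
\bibitem[BuP]{BuP} K.-U. Bux and R. P\'erez. On the growth of iterated monodromy groups. {\em Contemp. Math.} 394 (2006). arXiv:math/0405456.
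\bibitem[DH]{DH} A. Douady and J. H. Hubbard. {\em \'Etude dynamique des polyn\^omes complexes}. Publ. Math. d'Orsay, 1984--85.
\bibitem[D+]{D} A. Dougherty, L. Kindelin, A. Reaves, A. Walker and N. Zakahi. Iterated monodromy groups of intermediate growth. arXiv:1208.1063.
\bibitem[F]{F} D. Francoeur. On the subexponential growth of groups acting on rooted trees. arXiv:1702.08047.
\bibitem[Gri]{Gri} R. Grigorchuk. Degrees of growth of finitely generated groups and the theory of invariant means. {\em Izv. Akad. Nauk SSSR Ser. Mat.} 48 (1984).
\bibitem[G\.Z]{GZ} R. Grigorchuk and A. \.Zuk. On a torsion-free weakly branch group defined by a three state automaton. {\em Internat. J. Algebra Comput.} 12 (2002).
\bibitem[Gro]{Gro} M. Gromov. Groups of polynomial growth and expanding maps. {\em Publ. Math. IH\'ES} 53 (1981).
\bibitem[HP]{HP} P. Ha\"issinsky and K. M. Pilgrim. Finite type coarse expanding conformal dynamics. {\em Groups Geom. Dyn.} 5 (2011). arXiv:0802.1173.
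\bibitem[HM]{HM} M. Hlushchanka and D. Meyer. Exponential growth of some iterated monodromy groups. arXiv:1610.02814.
\bibitem[MNZ]{MNZ} N. Matte Bon, V. Nekrashevych and T. Zheng. Liouville property for groups and conformal dimension. arXiv:2305.14545.
\bibitem[N1]{N1} V. Nekrashevych. {\em Self-similar groups}. Math. Surveys Monogr. 117, Amer. Math. Soc., 2005.
\bibitem[N2]{N2} V. Nekrashevych. Iterated monodromy groups. In {\em Groups St Andrews 2009 in Bath}, Cambridge Univ. Press, 2011.
\bibitem[OW]{OW} D. Ornstein and B. Weiss. Every transformation is bilaterally deterministic. {\em Israel J. Math.} 21 (1975).
\bibitem[St]{St} J. Stallings. Topology of finite graphs. {\em Invent. Math.} 71 (1983).
\bibitem[VW]{VW} S. Verd\'u and T. Weissman. The information lost in erasures. {\em IEEE Trans. Inform. Theory} 54 (2008).
\end{thebibliography}

\end{document}
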